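\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{coro}[prop]{Corollary}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\A{{\bf A}}
\def\F{{\bf F}}
\def\cO{{\cal O}}
\def\oF{\overline{F}}
\def\p{\varphi}
\def\ra{\rightarrow}
\def\Gr{{\rm Gr}}
\def\Pic{{\rm Pic}\,}
\def\Br{{\rm Br}\,}
\def\Card{{\rm Card}\,}

\title{Rational points on some Mukai--Umemura bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over every number field $F$ we construct smooth rational Fano varieties $X$
of Picard rank two, fibered in Mukai--Umemura threefolds over a quaternionic
projective space. For an open cone of ample classes $L$, which does not
contain $-K_X$, we prove an asymptotic formula for the number of all
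$F$-rational points of bounded $L$-height. For suitable heights coming from
projective embeddings, this number is smaller than the
Peyre--Batyrev--Tschinkel prediction by an arbitrarily large factor.
Removing points cannot correct a deficit. Thus the thin set version of
Manin's conjecture, with its predicted constant, is false for ample
polarizations of smooth Fano varieties.
\end{abstract}

\section{Mukai--Umemura bundles}

Let $F$ be a number field. Choose $u \in F$ such that $u^2-5$ is not a square,
and $w \in F^*$ which is not a norm from $F(\sqrt{u^2-5})$. The relations
\[ {\bf i}^2 = u^2-5, \qquad {\bf j}^2 = w, \qquad {\bf ij} = -{\bf ji} \]
define a quaternion division algebra $A$ over $F$. For $F=\Q$, the choice
$u=2$, $w=-1$ gives Hamilton's quaternions. The group $G = {\rm PGL}_1(A)$ is
an anisotropic inner form of ${\rm PGL}_2$.

Let ${\rm PGL}_2$ act on the space $R = {\rm Sym}^{12} \otimes \det^{-6}$ of
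binary forms of degree $12$. Denote by $M_0 \subset \P(R \oplus F)$ the
closure of the orbit of
\[ \bigl( t_0t_1(t_0^{10} + 11 t_0^5t_1^5 - t_1^{10}) : 1 \bigr). \]
We use the following results of Mukai and Umemura (\cite{MU}, see also
\cite[\S 3]{Do}). The variety $M_0$ is a smooth Fano threefold. Its
hyperplane section $M_0 \cap \P(R)$ is an anticanonical divisor which
generates the geometric Picard group, and it is the union of the orbits of
$t_0^{11}t_1$ and $t_0^{12}$. The complement of this divisor is a single
orbit, with the icosahedral group ${\mathfrak A}_5$ as geometric stabilizer.

Twisting by the cocycle of $A$, we obtain a $G$-variety $M$ over $F$ with a
$G$-invariant anticanonical divisor $D_M$.

\begin{prop}
One has $D_M(F) = \emptyset$ and $M(F) \neq \emptyset$.
\label{points}
\end{prop}

\noindent
{\em Proof.} A point of $D_M$ is a form with a unique root of multiplicity at
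least $11$. An $F$-point of $D_M$ would therefore give an $F$-point on the
conic of $A$, and there is none.

The icosahedral subgroups of $G(\oF)$ are conjugate to each other and equal to
their normalizers. Taking stabilizers thus identifies the $F$-points of
$M \setminus D_M$ with the Galois-stable icosahedral subgroups. We construct
such a subgroup, regarding $G$ as the special orthogonal group of the
quadratic form $x \mapsto x^2$ on pure quaternions. The vectors
\[ {\bf i}, \qquad (u+\sqrt5)\,{\bf j} + {\bf ij}, \qquad
(u-\sqrt5)\,{\bf j} + {\bf ij} \]
are pairwise orthogonal and not isotropic. Rescale them over $\oF$ to an
orthonormal basis $e_1,e_2,e_3$, and put $\gamma = (1+\sqrt5)/2$. The six lines
spanned by $e_r \pm \gamma e_{r+1}$ $(r \in \Z/3)$ are the axes through the
vertices of a regular icosahedron. A Galois automorphism fixing $\sqrt5$ can
only change the signs of the $e_r$. Any other one interchanges $e_2$ and $e_3$
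up to sign and replaces $\gamma$ by $-\gamma^{-1}$. In both cases the set of
six lines is preserved. So the rotation group of this icosahedron is
Galois-stable. \hfill $\Box$

\medskip

Let $m \geq 13$. The group $G$ acts from the right on the projective space
$\P^{4m-1}$ of $F$-lines in $A^m$. Over $\oF$, the elements of $A^m$ become
$2m \times 2$ matrices. Denote by $Y \subset \P^{4m-1}$ the open subset of
matrices of rank $2$. Its complement has codimension $2m-1$. The map
$y \mapsto yA$ makes $Y$ a $G$-torsor over the variety $\Gr$ of right
$A$-submodules of rank one in $A^m$. This variety is a form of the
Grassmannian $\Gr(2,2m)$. We put
\[ X = Y \times^G M, \qquad D = Y \times^G D_M, \qquad U = X \setminus D. \]
Points of $X$ are written $[y,\p]$, with $[yg,\p] = [y,g\p]$. We denote by $h$
the Pl\"ucker class on $\Gr$, and also its pullback to $X$. Its pullback to
$Y$ is $\cO(2)$.

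\begin{prop}
The variety $X$ is a smooth $F$-rational Fano variety of dimension $4m-1$.
One has
\[ \Pic X = \Pic X_{\oF} = \Z D \oplus \Z h, \qquad -K_X = D + 2mh, \]
and the class $kD + lh$ is very ample if $l > 6k > 0$.
\label{fano}
\end{prop}

\noindent
{\em Proof.} The torsor $Y \ra \Gr$ is trivial over the affine space $A^{m-1}$
where the first coordinate is invertible. Hence $X$ is birational to
$A^{m-1} \times M$. By a theorem of Kuznetsov and Prokhorov
\cite[Theorem 1.1]{KP}, a smooth prime Fano threefold of genus $12$ over a field
of characteristic zero is rational as soon as it has a rational point. By
\ref{points} this applies to $M$. So $X$ is $F$-rational.

Over $\oF$, the bundle $X \ra \Gr$ is Zariski locally trivial. This gives the
Picard group, whose generators are defined over $F$. The divisor $D_M$ is cut
out by a $G$-invariant section of $-K_M$, because $G$ has no characters.
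Therefore $-K_{X/\Gr} = D$, while $-K_{\Gr} = 2mh$.

Let ${\cal S} \subset V \otimes \cO$, $V = \oF^{2m}$, be the tautological
bundle on $\Gr_{\oF}$. We have closed embeddings
\[ X_{\oF} \subset \P\bigl({\rm Sym}^{12}{\cal S} \oplus
(\Lambda^2{\cal S})^{\otimes 6}\bigr) \subset \Gr_{\oF} \times
\P\bigl({\rm Sym}^{12}V \oplus (\Lambda^2V)^{\otimes 6}\bigr). \]
The hyperplane class of the last factor restricts to $D+6h$. Hence
$k(D+6h) + (l-6k)h$ is very ample for $l > 6k > 0$. In particular, $-K_X$ is
ample. \hfill $\Box$

\medskip

For $\p \in M(F)$, let $\Gamma_\p \subset G$ be its stabilizer. The morphism
\[ \pi_\p \,:\, Y \ra U, \qquad \pi_\p(y) = [y,\p], \]
is a torsor under $\Gamma_\p$, so it is finite \'etale of degree $60$. Every
$F$-point of $\Gr$ has the form $yA$ with $y \in Y(F)$, and the fiber of $X$
over it is identified with $M$ by $\p \mapsto [y,\p]$. Let $\Phi$ be a set of
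representatives for the $G(F)$-orbits in $M(F)$. By \ref{points}, we obtain a
disjoint union
\begin{equation}
X(F) = U(F) = \bigsqcup_{\p \in \Phi} \pi_\p(Y(F)).
\label{union}
\end{equation}

\begin{prop}
All regular functions on $U_{\oF}$ are constant, and the cone of effective
divisors of $X$ is generated by $D$ and $h$. Moreover,
$\Pic U_{\oF} = \Z h$ and $\Br U = \Br F$.
\label{open}
\end{prop}

\noindent
{\em Proof.} The first statement holds for $Y$, hence for $U$. If $kD+lh$ is
effective, then restriction to a general fiber gives $k \geq 0$, and pullback
to $Y$ gives $l \geq 0$. The Picard group of $U_{\oF}$ is read off from
\ref{fano}.

Consider the Hochschild--Serre spectral sequence for ${\bf G}_m$ and the
${\mathfrak A}_5$-cover $Y_{\oF} \ra U_{\oF}$. Its terms of total degree two
are
\[ H^2({\mathfrak A}_5, \oF^*) = \Z/2, \qquad
H^1({\mathfrak A}_5, \Z) = 0, \qquad (\Br Y_{\oF})^{{\mathfrak A}_5} = 0, \]
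where the last equality follows from purity. The image of $\Pic U_{\oF}$ has
index $2$ in $\Pic Y_{\oF} = \Z$, so the differential
$\Pic Y_{\oF} \ra H^2({\mathfrak A}_5, \oF^*)$ is surjective. Thus
$\Br U_{\oF} = 0$. It follows that $\Br U/\Br F$ embeds in
$H^1(F, \Pic U_{\oF}) = H^1(F,\Z) = 0$. \hfill $\Box$

\medskip

For the rest of the paper we fix positive integers $k,l$ and set
\begin{equation}
L = kD + lh, \qquad 6k < l < \frac{mk}{2}, \qquad a = \frac{2m}{l},
\qquad s = ak > 4.
\label{cone}
\end{equation}
For instance, one can take $m=15$ and $L = D+7h$. The class $L$ is very ample,
and
\begin{equation}
aL + K_X = (s-1)D.
\label{adjoint}
\end{equation}

\section{Heights on the fibers}

For a place $v$ of $F$, let $|\cdot|_v$ be the absolute value on $F_v$
normalized as in the product formula. If $v$ is finite, we write $\cO_v$ for
the ring of integers, $k_v$ for the residue field and $q_v$ for its order. The
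ring of adeles is $\A_F$. We fix integral models of all varieties and
morphisms of Section 1 away from finitely many places. Then symbols like
$Y(\cO_v)$ and $U(k_v)$ make sense for almost all $v$.

\begin{dfn}
{\rm An {\em adelic metric} on a line bundle is a family of continuous $v$-adic
metrics $\|\cdot\|_v$, almost all of which come from one integral model. Its
{\em height} is $H(x) = \prod_v \|\sigma(x)\|_v^{-1}$, where $\sigma$ is a
local section not vanishing at the rational point $x$. An {\em $L$-height} on
$X$ is the height of an adelic metric on $L$, and we regard the metric as part
of the data. For $B>0$ we put
\[ N(H,B) = \Card \{ x \in X(F) \mid H(x) \leq B \}. \]}
\end{dfn}

Choose heights $H_h$ on $\Gr$, $H_M$ on $M$ and $H_D$ on $X$, associated with
$h$, $D_M$ and $D$. Let $\sigma_D$ be the canonical section of $\cO(D)$. We may
assume that $\|\sigma_D\|_v \leq 1$ for all $v$. Then $H_D \geq 1$ on
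$X(F) = U(F)$. Every $L$-height lies between two positive multiples of
$H_D^k H_h^l$.

\begin{theo}
There exist a compact subset $C \subset Y(\A_F)$ and positive constants
$c_1, c_2$ with the following properties:

{\rm (i)} every point of $\Gr(F)$ is the image of some $y \in Y(F) \cap C$;

{\rm (ii)} $H_M(\p) \leq c_1 H_D([y,\p])$ for all $y \in Y(F) \cap C$ and
$\p \in M(F)$;

{\rm (iii)} for every $B>0$, at most $c_2B^{2m}$ points of $\Gr(F)$ satisfy
$H_h \leq B$.
\label{fiber}
\end{theo}

\noindent
{\em Proof.} The map $Y(F_v) \ra \Gr(F_v)$ is open and surjective, and its
target is compact. So some compact subset $C_v \subset Y(F_v)$ maps onto
$\Gr(F_v)$. For almost all $v$ we can take $C_v = Y(\cO_v)$. Then
$Y(\A_F) = (\prod_v C_v) \cdot G(\A_F)$. Since $G$ is semisimple and
anisotropic, $G(\A_F) = C' \cdot G(F)$ for some compact set $C'$
\cite[Theorem 5.5]{PR}. The set $C = (\prod_v C_v) \cdot C'$ satisfies (i).

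The pullback of $D$ to $Y \times M$ is $Y \times D_M$. Its line bundle
inherits one adelic metric from $X$ and another from $M$. Their ratio is
continuous on $Y(F_v) \times M(F_v)$ for every $v$, and equals $1$ on
$Y(\cO_v) \times M(F_v)$ for almost all $v$. Hence the product of these ratios
is bounded above and below on the compact set $C \times M(\A_F)$. This gives
(ii).

In the same way, the usual height of $y \in Y(F) \cap C$ in $\P^{4m-1}$ is at
most a constant times $H_h(yA)^{1/2}$. By Schanuel's theorem \cite{Sc}, the
space $\P^n$ has $O(B^{n+1})$ rational points of usual height at most $B$.
Together with (i), this gives (iii). \hfill $\Box$

\begin{coro}
For every $L$-height $H$ there is a constant $c_3$ such that
\[ \Card \{ x \in X(F) \mid H(x) \leq B, \; H_D(x) \geq T \}
\leq c_3 T^{4-s} B^a \]
for all $T \geq 1$ and $B>0$. In particular, $N(H,B) \leq c_3B^a$.
\label{tail}
\end{coro}

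\noindent
{\em Proof.} The anticanonical embedding of $M$ admits a finite linear
projection to $\P^3$. Hence $M$ has $O(T^4)$ rational points with
$H_M \leq T$. By \ref{fiber}(i),(ii), each fiber of $X(F) \ra \Gr(F)$ contains
$O(T^4)$ points with $H_D \leq 2T$, uniformly in the fiber. If $H(x) \leq B$
and $H_D(x) \geq T$, then the image of $x$ in $\Gr$ has height
$O((B/T^k)^{1/l})$. By \ref{fiber}(iii), the number of points with $H \leq B$
and $T \leq H_D \leq 2T$ is therefore
\[ O\bigl( T^4 (B/T^k)^{2m/l} \bigr) = O(T^{4-s}B^a). \]
We replace $T$ by $2^jT$ and sum over $j \geq 0$. The sum converges because
$s>4$. \hfill $\Box$

\section{Tamagawa numbers}

We recall the measures of Peyre \cite{Pe95} and Batyrev--Tschinkel
\cite{BT98} in our situation. Put $n = 4m-1 = \dim X$. By (\ref{adjoint}), the
bundles $L^{\otimes 2m}|_U$ and $K_U^{-\otimes l}$ are isomorphic. We fix an
isomorphism. By \ref{open} it is unique up to $F^*$, and by the product formula
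the choice will not matter.

An $L$-height $H$ now gives $v$-adic metrics on $K_U^{-1}$, and hence measures
on $U(F_v)$. In local coordinates,
\[ \tau_{H,v} = \Bigl\| \frac{\partial}{\partial x_1} \wedge \cdots \wedge
\frac{\partial}{\partial x_n} \Bigr\|_v \, dx_1 \cdots dx_n. \]
Here $dx$ gives volume $1$ to $\cO_v$, is Lebesgue measure at a real place, and
is twice Lebesgue measure at a complex place. Suppose that $H'$ is obtained
from $H$ by dividing the metrics on $L$ by positive functions $\rho_v$, so that
$H' = H \prod_v \rho_v$. Then
\begin{equation}
\tau_{H',v} = \rho_v^{-a}\, \tau_{H,v}.
\label{change}
\end{equation}

\begin{prop}
The measures $\tau_{H,v}$ are finite. For almost all $v$, each fiber of the
reduction map $U(\cO_v) \ra U(k_v)$ has measure $q_v^{-n}$, and
\[ \Card U(k_v) = \Card Y(k_v), \qquad
\tau_{H,v}(U(F_v)) = 1 + q_v^{-1} + O(q_v^{-2}). \]
\label{local}
\end{prop}

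\noindent
{\em Proof.} By (\ref{adjoint}), we have
$\tau_{H,v} = \|\sigma_D\|_v^{s-1}\nu_v$, where the measures $\nu_v$ on
$X(F_v)$ come from an adelic metric on $-K_X$. This proves finiteness. For
almost all $v$, every residue disc of $X$ has $\nu_v$-measure $q_v^{-n}$, while
$\|\sigma_D\|_v$ equals $1$ on $U(\cO_v)$ and is at most $q_v^{-1}$ elsewhere.
So the complement of $U(\cO_v)$ has $\tau_{H,v}$-measure $O(q_v^{-3})$.

By Lang's theorem, a connected algebraic group over a finite field has the
same number of points as its quotient by a finite \'etale subgroup, and all
its torsors are trivial. Thus $U(k_v)$ and $Y(k_v)$ both have
$\Card \Gr(k_v) \cdot \Card G(k_v)$ elements. Finally,
$\Card Y(k_v) = q_v^n + q_v^{n-1} + O(q_v^{n-2})$, since $\P^n \setminus Y$ has
codimension at least $2$. \hfill $\Box$

\begin{dfn}
{\rm Put $\lambda_v = 1-q_v^{-1}$ for finite $v$ and $\lambda_v = 1$ for
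infinite $v$. Let
$\kappa = |{\rm disc}\,F|^{-n/2}\,{\rm Res}_{z=1}\zeta_F(z)$. Define measures
on $U(\A_F)$ and on $Y(\A_F)$ by
\[ \tau_H = \kappa \prod_v \lambda_v \tau_{H,v}, \qquad
\tau_H^\p = \kappa \prod_v \lambda_v\, \pi_\p^*\tau_{H,v} \quad
(\p \in M(F)), \]
where $\pi_\p^*$ denotes pullback by the local isomorphism
$Y(F_v) \ra U(F_v)$. The {\em Tamagawa number} of $H$ is
\[ \tau(H) = \tau_H(U(\A_F)) =
\kappa \prod_v \lambda_v \tau_{H,v}(U(F_v)). \]}
\end{dfn}

\noindent
By \ref{local}, the number $\tau(H)$ is finite and positive.

\section{Rational points on $X$}

Let $H_{\P}$ be the $(n+1)$-st power of the usual height on $\P^n$. This is an
anticanonical height. Let $\mu = \kappa \prod_v \lambda_v \mu_v$ be its
Tamagawa measure. The next statement combines Schanuel's theorem, in Peyre's
form \cite{Pe95}, with Ekedahl's sieve for the complement of $Y$
\cite[\S 3]{BBL}.

\begin{theo}
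Let $\Sigma$ be a finite set of places containing the infinite places and those
where the model of $Y$ is not defined. For $v \in \Sigma$, let
$W_v \subset \P^n(F_v)$ be a Borel set whose boundary has measure zero. Put
$W = \prod_{v \in \Sigma} W_v \times \prod_{v \notin \Sigma} Y(\cO_v)$. Then
\[ \Card \{ y \in \P^n(F) \cap W \mid H_{\P}(y) \leq B \} =
\Bigl( \frac{\mu(W)}{n+1} + o(1) \Bigr) B, \quad B \ra \infty. \]
\label{sieve}
\end{theo}

\begin{theo}
For every $L$-height $H$ one has
\[ N(H,B) = c(H) B^a (1+o(1)), \quad B \ra \infty, \]
where $c(H)$ is the sum of the convergent series of positive terms
\[ c(H) = \frac{1}{4m} \sum_{\p \in \Phi}
\frac{\tau_H^\p(Y(\A_F))}{\Card \Gamma_\p(F)}. \]
\label{t1}
\end{theo}

\noindent
{\em Proof.} For $\p \in \Phi$ and $T \geq 1$ put
\[ W_{\p,T} = \Bigl\{ (y_v) \in Y(\A_F) \Bigm|
\prod_v \|\sigma_D(\pi_\p(y_v))\|_v^{-1} \leq T \Bigr\}. \]
Each factor in this product is a proper function on $Y(F_v)$ with values
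$\geq 1$. For almost all $v$, the map $\pi_\p$ is finite \'etale over $\cO_v$.
For these $v$ the factor equals $1$ on $Y(\cO_v)$ and is at least $q_v$
elsewhere. Hence, for a large finite set $\Sigma$,
\[ W_{\p,T} = W' \times \prod_{v \notin \Sigma} Y(\cO_v) \]
with $W'$ compact in $\prod_{v \in \Sigma} Y(F_v)$. On the boundary of $W'$ the
product equals $T$. After excluding countably many values of $T$, this
boundary has measure zero for every $\p$.

The bundle $K_Y^{-1}$ has the metrics pulled back from $K_U^{-1}$ by $\pi_\p$,
and the metrics restricted from $\P^n$. Let $f_v$ be the ratio of the first to
the second, and $f = \prod_v f_v$. Then
\[ H(\pi_\p(y))^a = H_{\P}(y)/f(y), \qquad \tau_H^\p = f\mu. \]
Enlarging $\Sigma$, we may assume that $f_v = 1$ on $Y(\cO_v)$ for
$v \notin \Sigma$. So the restriction of $f$ to $W_{\p,T}$ is a positive
continuous function of the coordinates in $\Sigma$. We approximate $W'$ from
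inside and outside by finite disjoint unions of boxes on which $f$ is nearly
constant, and apply \ref{sieve} to each box. This yields
\[ \Card \{ y \in Y(F) \cap W_{\p,T} \mid H(\pi_\p(y)) \leq B \} =
\Bigl( \frac{\tau_H^\p(W_{\p,T})}{4m} + o(1) \Bigr) B^a. \]

By \ref{fiber}(i),(ii), the set $Y(F) \cap W_{\p,T}$ is empty for all but
finitely many $\p \in \Phi$. When it is empty, the last formula shows that
$\tau_H^\p(W_{\p,T}) = 0$. Each nonempty fiber of $\pi_\p$ on $Y(F)$ has
$\Card \Gamma_\p(F)$ elements. By (\ref{union}), the number of $x \in X(F)$
with $H(x) \leq B$ and $H_D(x) \leq T$ is thus $(c_T + o(1))B^a$, where
\[ c_T = \frac{1}{4m} \sum_{\p \in \Phi}
\frac{\tau_H^\p(W_{\p,T})}{\Card \Gamma_\p(F)}. \]
By \ref{tail}, we have $c_T \leq c_3$, and the number of remaining points is at
most $c_3T^{4-s}B^a$. As $T \ra \infty$, the numbers $c_T$ increase to $c(H)$.
\hfill $\Box$

\medskip

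We now come to the main result. Its proof does not use \ref{sieve} or \ref{t1}.

\begin{theo}
For every $\varepsilon > 0$ there exists an $L$-height $H$ such that
\[ N(H,B) \leq \varepsilon\, \tau(H) B^a \]
for all $B>0$. One can choose $H$ so that some power $H^d$ is the usual height
of a closed embedding of $X$ into a projective space over $F$.
\label{t2}
\end{theo}

\noindent
{\em Proof.} Embed $X$ in $\P^N$ by means of $L$. Let $z = (z_0, \ldots, z_N)$
be homogeneous coordinates, $\|z\|_v = \max_i |z_i|_v$, and
$H_0 = \prod_v \|z\|_v$. Fix $\p_0 \in M(F)$ and a real number $T>1$. We shall
increase the heights of all rational points with $H_D \leq T$ by a large
factor, while changing the Tamagawa number much less. The constants $c_i$ below
do not depend on $T$.

\medskip
\noindent
{\em Step 1: choice of primes.} There are finitely many $\p \in M(F)$ with
$H_M(\p) \leq c_1T$. Write each of them as $g_\p \p_0$ with $g_\p \in G(\oF)$.
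Let $E \supset F$ be a finite Galois extension of $\Q$ over which these $g_\p$
and all points of $\Gamma_{\p_0}$ are defined. Denote by ${\cal P}$ the set of
sufficiently large rational primes which split completely in $E$. The meaning
of ``sufficiently large'' may depend on $T$.

Let $v$ be a place of $F$ above $p \in {\cal P}$. Then $F_v = \Q_p$, and $E$
embeds in $F_v$ over $F$. As $p$ is large, the $g_\p$ lie in $G(\cO_v)$, the
projection of $C$ to $Y(F_v)$ lies in $Y(\cO_v)$, and \ref{local} holds for
$H_0$ at $v$. Moreover, the embedding in $\P^N$ extends over $\cO_v$, and
$\pi_{\p_0}$ extends to a torsor under a constant group of order $60$. Put
\[ \Omega_v = \pi_{\p_0}(Y(k_v)) \subset U(k_v) \subset \P^N(\F_p). \]

If $x \in X(F)$ and $H_D(x) \leq T$, then by \ref{fiber} we have $x = [y,\p]$
with $y \in Y(F) \cap C$ and $H_M(\p) \leq c_1T$. Thus $x = \pi_{\p_0}(yg_\p)$
with $yg_\p \in Y(\cO_v)$. We have shown that
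\begin{equation}
H_D(x) \leq T \quad \Longrightarrow \quad (x \bmod v) \in \Omega_v.
\label{trapped}
\end{equation}
On the other hand, $\Omega_v$ has $\Card Y(k_v)/60 = \Card U(k_v)/60$
elements. Let $\theta_v$ be the proportion of the measure $\tau_{H_0,v}$ carried
by the points which reduce to $\Omega_v$. By \ref{local},
\begin{equation}
\theta_v \leq 1/60.
\label{small}
\end{equation}

\medskip
\noindent
{\em Step 2: construction of the height.} Put $d_p = (N+1)(p-1)$. If
$\xi \in \P^N(\F_p)$ has coordinate $\xi_i = 1$, then the form
\[ z_i^{p-1} \prod_{j \neq i}
\bigl( z_i^{p-1} - (z_j - \xi_j z_i)^{p-1} \bigr) \]
has degree $d_p$. It takes the value $1$ at $\xi$ and vanishes at all other
points of $\P^N(\F_p)$. We add these forms over $\xi \in \Omega_v$ and use the
Chinese remainder theorem. We obtain a form $f_p$ of degree $d_p$ over the
integers of $F$ with the following property: for each $v \mid p$, its reduction
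modulo $v$ is nonzero on $\Omega_v$ and zero on
$\P^N(\F_p) \setminus \Omega_v$. Since only $f_p \bmod p$ matters, we can take
the coefficients of $f_p/p$ to be bounded at all infinite places, independently
of $p$ and $T$.

For a finite set $S \subset {\cal P}$ define
\[ H_S(x) = \prod_v \max \Bigl( \|z\|_v, \;
\max_{p \in S} |f_p(z)/p|_v^{1/d_p} \Bigr) = H_0(x) \prod_v \rho_v(x), \]
where $\rho_v$ is the $v$-th factor divided by $\|z\|_v$. This is an
$L$-height. If $d$ is a common multiple of the $d_p$, then $H_S^d$ is the usual
height of the embedding given by all monomials of degree $d$ and the forms
$(f_p/p)^{d/d_p}$.

All $\rho_v$ are $\geq 1$. At a finite place not above $S$ we have
$\rho_v = 1$. For $v \mid p$, $p \in S$, and $x \in X(F_v)$ we have
\[ \rho_v(x) = \left\{ \begin{array}{ll}
p^{1/d_p} & \mbox{if } (x \bmod v) \in \Omega_v, \\
1 & \mbox{otherwise.} \end{array} \right. \]
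The form $f_p/p$ has at most $(d_p+1)^N$ terms, and the numbers
$(d_p+1)^{N/d_p}$ are bounded. Hence
$\prod_{v \mid \infty} \rho_v \leq c_4$, with $c_4$ independent of $S$. Put
\[ \Delta = \prod_{p \in S} \prod_{v \mid p} p^{1/d_p}. \]

\medskip
\noindent
{\em Step 3: comparison.} By (\ref{trapped}), the rational points with
$H_D \leq T$ satisfy $H_S \geq \Delta H_0$. All other rational points satisfy
$H_S \geq H_0$. Applying \ref{tail} to $H_0$, we get
\begin{equation}
N(H_S,B) \leq c_3 \bigl( \Delta^{-a} + T^{4-s} \bigr) B^a
\label{upper}
\end{equation}
for all $B>0$. By (\ref{change}), passing from $H_0$ to $H_S$ multiplies the
local volume at a place $v$ above $p \in S$ by
\[ \theta_v\, p^{-a/d_p} + (1-\theta_v) \; \geq \; p^{-a\theta_v/d_p}
\; \geq \; p^{-a/(60d_p)}. \]
Here we used the convexity of the exponential function and (\ref{small}).
Therefore
\begin{equation}
\tau(H_S) \geq c_4^{-a} \Delta^{-a/60}\, \tau(H_0).
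\label{lower}
\end{equation}

Adding a prime $p$ to $S$ multiplies $\Delta^a$ by $p^{a[F:\Q]/d_p}$. This
factor is at most $2$, since $p$ is large. The product of these factors over
${\cal P}$ diverges, because $\sum_{p \in {\cal P}} 1/p = \infty$ by
Chebotarev's theorem. So we can choose $S$ with
\[ T^{s-4} \leq \Delta^a \leq 2T^{s-4}. \]
Then (\ref{upper}) and (\ref{lower}) give
\[ N(H_S,B) \leq c_5\, T^{-59(s-4)/60}\, \tau(H_S) B^a \]
for all $B>0$. For large $T$, the height $H = H_S$ has the required properties.
\hfill $\Box$

\section{Conclusions}

For an ample class $L$ on a Fano variety $X$, let $a(L)$ be the least real
number such that $a(L)L + K_X$ lies in the effective cone. Let $b(L)$ be the
codimension of the minimal face of that cone containing this class. Manin's
conjecture \cite{FMT,BM} was given a leading constant by Peyre \cite{Pe95} for
$L = -K_X$, and by Batyrev and Tschinkel \cite{BT98} for general $L$. With the
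thin exceptional set proposed in \cite{Pe03}, it reads as follows
(see \cite[Conjecture 1.2]{LST} and \cite[Conjecture 2.1 and \S 2.5]{LS}):

\begin{conj}
Let $X$ be a smooth Fano variety over a number field $F$ such that $X(F)$ is not
thin, and let $H$ be the height of an adelically metrized ample line bundle
$L$. Then there is a thin set $Z \subset X(F)$ such that
\[ \Card \{ x \in X(F) \setminus Z \mid H(x) \leq B \} \sim
c\, B^{a(L)} (\log B)^{b(L)-1}, \quad B \ra \infty, \]
where $c$ is the Peyre--Batyrev--Tschinkel constant.
\label{conjecture}
\end{conj}

Suppose that $a(L)L+K_X$ is represented by a rigid effective divisor, with
complement $U$. In this case the constant is
\[ c = \alpha_U(L) \cdot \Card (\Br U/\Br F) \cdot
\tau_H\bigl(U(\A_F)^{\rm Br}\bigr), \]
where $\alpha_U(L)>0$ depends neither on the metric nor on $Z$. Older versions
use $H^1(F, \Pic U_{\oF})$ instead of the Brauer group, and the closure of the
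rational points in $X(\A_F)$ instead of the Brauer--Manin set.

The closest earlier counterexample is due to Lehmann and Tanimoto \cite{LT}.
They show that the growth rate can be wrong outside every thin set on a
threefold whose anticanonical class is big but not ample, and they note that
the case of smooth Fano varieties remained open.

The fundamental group of $U$ has been regarded with caution before. The
predictions in \cite[Conjecture 6.5]{Sa} and \cite[\S 2.3]{LT} assume that it
is trivial, and the constant in \cite[\S 8]{Mo} assumes that it is abelian.
The formulations in \cite{BT98,LST,LS} make no such assumption. Leading
constants which are sums over field extensions go back at least to Schmidt
\cite{Sch}, and Yasuda \cite{Ya} used a decomposition like (\ref{union}) in a
heuristic study of quotients of projective spaces. The idea of testing the
constant by varying the metric is due to Peyre \cite{Pe95}. Step 1 in the proof
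of \ref{t2} is a quantitative form of Minchev's argument \cite{Mi} that
\'etale covers obstruct strong approximation. For the related fact that
equidistribution forces thin sets to have density zero, see \cite{BL}.

Now let $X$ be the Fano variety of Section 1 and let $L$ be as in (\ref{cone}).
Since $X$ is $F$-rational, $X(F)$ is not thin, and the complement of any thin
set is dense in $X(\A_F)$ \cite[Chapter 3]{Se}. By \ref{open} and
(\ref{adjoint}), we have $a(L) = a$ and $b(L) = 1$, and the adjoint divisor
$(s-1)D$ is rigid. Both $\Br U/\Br F$ and $H^1(F,\Pic U_{\oF})$ vanish. So all
the versions above predict
\[ c = \alpha_U(L)\, \tau(H). \]
Apply Theorem \ref{t2} with $\varepsilon < \alpha_U(L)$. For the resulting
height, no subset of $X(F)$ has the predicted number of points.
{\em Hence Conjecture \ref{conjecture} is false over every number field.}

By Theorem \ref{t1}, the exponents $a(L)$ and $b(L)$ are correct in these
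examples, and the true constant is a sum over the icosahedral covers $\pi_\p$.
The class $-K_X$ does not satisfy (\ref{cone}), and our results do not decide
the anticanonical case of the conjecture.

\end{document}
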